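\documentclass[leqno,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
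\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Av}{Av}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\title{Rates of convergence to tangent cones of\\ singular Hermitian Yang--Mills connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We estimate the rate at which an arbitrary admissible Hermitian Yang--Mills connection converges to its tangent cone, allowing singular cones and bubbling.
  The rate is always at least $(-\log|z|)^{-1/2}$, up to a doubly logarithmic factor, and we give a necessary and sufficient algebraic condition for it to be polynomial.
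  If this condition fails and the graded sheaf of the optimal algebraic tangent cone is locally free, then the rate is exactly $(-\log|z|)^{-1/2}$.
\end{abstract}

{\small\noindent\textbf{MSC2020:} 53C07; 14J60, 32Q15}

\section{Introduction}

Let $B\subset\C^n$ be the unit ball, with a K\"ahler form $\omega=\omega_0+O(|z|^2)$, where $\omega_0$ is the Euclidean form.
A unitary connection $A$ on a Hermitian vector bundle $(E,H)$ is Hermitian Yang--Mills (HYM) if
\[
  \rF_A^{0,2}=0\quad\text{and}\quad i\Lambda\rF_A=0 .
\]
It is admissible on $B$ if it is defined outside a closed set of locally finite $(2n-4)$--dimensional Hausdorff measure and $\rF_A\in L^2_\loc(B)$.
In that case, by Bando and Siu \cite[Theorem 2]{BS}, $(E,\delbar_A)$ extends to a reflexive sheaf $\sE$, the metric $H$ is smooth wherever $\sE$ is locally free, and local holomorphic sections of $\sE$ are locally bounded with respect to $H$.
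Singularities occur only for $n\geq3$, which we assume.
A projectively HYM connection becomes HYM after a conformal change of $H$, so the upper bounds below also apply to the projective connection it induces.

Chen and Sun determined the tangent cone of $A$ at $0$ in terms of $\sE$.
Let $\hat B$ be the blow-up of $B$ at $0$, with exceptional divisor $D=\P^{n-1}$.
We write $\sigma$ for the projections of both $\hat B$ and $\C^n\setminus\{0\}$ to $\P^{n-1}$.
Stability always means slope stability, and $\mu(\sO(1))=1$.
By \cite{CS3}, $\sE|_{B\setminus\{0\}}$ has a reflexive extension $\hat\sE$ to $\hat B$ for which the Harder--Narasimhan slopes of the torsion-free sheaf $\sF:=\hat\sE|_D$ differ by less than one.
Such an $\sF$ is called an optimal algebraic tangent cone.
Denote its Harder--Narasimhan quotient of slope $\mu$ by $\sG_\mu$.
Refine the Harder--Narasimhan filtration to a filtration $0=\sF_0\subset\dots\subset\sF_\ell=\sF$ whose quotients $\sQ_j$ are torsion-free and stable, of slopes $\mu_1\geq\dots\geq\mu_\ell$.
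Let $Z\subset\P^{n-1}$ be the set where some $\sQ_j$ is not locally free; it has codimension at least two.
Set
\[
  X:=\P^{n-1}\setminus Z,\qquad \Omega:=\sigma^{-1}(X),\qquad \sS_\mu:=\bigoplus_{\mu_j=\mu}\sQ_j^{**}.
\]
Each $\sQ_j^{**}$ has an admissible Hermitian--Einstein metric $h_j$, unique up to scale \cite[Theorem 3]{BS}.
Over $\Omega$ define
\[
  (E_*,H_*):=\bigoplus_{j=1}^\ell(E_{*,j},H_{*,j}):=\bigoplus_{j=1}^\ell\bigl(\sigma^*\sQ_j,\,|z|^{2\mu_j}\sigma^*h_j\bigr).
\]
Its Chern connection $A_*$ is HYM with respect to $\omega_0$.

\begin{theorem}[{Chen--Sun \cite[Theorem 1.1]{CS4}}]
  \label{Thm_CS}
  Every sequence of pullbacks of $A$ under dilations $z\mapsto rz$ with $r\to0$ has a subsequence which, up to unitary isomorphisms, converges to $A_*$ in $C^\infty_\loc(\Omega)$.
\end{theorem}

In \cite{CS4} the convergence is smooth away from three sets: the singular set of the cone, the blow-up cycle, and the Zariski tangent cone of the singular set of $\sE$.
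The first two lie over $Z$ by the algebraic description given there.
So does the third, because $\hat\sE$ is locally free near $X\subset D$.

Chen and Sun left open the question of how fast this convergence is \cite[remark after Theorem 1.1]{CS1}.
The answer depends on the condition
\begin{equation}
  \label{Eq_P}
  \text{$\sG_\mu^{**}$ is polystable for every $\mu$;}
\end{equation}
equivalently, $\sG_\mu^{**}\cong\sS_\mu$ for every $\mu$.
Our main result is the following.

\begin{theorem}
  \label{Thm_Main}
  Let $A$ be an admissible HYM connection on $B$.
  There is a non-decreasing function $\varepsilon\colon(0,r_0]\to(0,\infty)$ with the following properties.
  For every open set $U\Subset X$ there are $r_U>0$ and a unitary isomorphism $(E,H)\cong(E_*,H_*)$ over $\sigma^{-1}(U)\cap\{|z|<r_U\}$ under which
  \[
    |z|^{k+1}\bigl|\nabla_{A_*}^k(A-A_*)\bigr|\leq C_{k,U}\,\varepsilon(|z|)\quad\text{for each }k\geq0 .
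  \]
  \begin{enumerate}
  \item In every case,
    \[
      \int_r^{r_0}\varepsilon(x)^2\,\frac{\rd x}{x}\leq C\log(-\log r)
      \quad\text{and}\quad
      \varepsilon(r)\leq C\left(\frac{\log(-\log r)}{-\log r}\right)^{1/2}.
    \]
  \item If $Z=\emptyset$, so that one can take $U=\P^{n-1}$, then $\varepsilon(r)\leq C(-\log r)^{-1/2}$.
  \item If \eqref{Eq_P} holds, then $\varepsilon(r)\leq Cr^\alpha$ for some $\alpha>0$.
  \end{enumerate}
\end{theorem}

\begin{remark}
  The closest earlier result is due to Jacob, S\'a Earp and Walpuski \cite[Theorem 1.2]{JSW}.
  They assume that $\sE$ is the pullback of a sum of stable vector bundles.
  They obtain the rate $(-\log|z|)^{-1/2}$, and a polynomial rate if there is one summand.
  (In \cite{CS1} the polynomial rate is attributed to them for any number of summands, and we claim no novelty in that case.)
  After twisting the summands, their setting is a special case of the one in which both $Z=\emptyset$ and \eqref{Eq_P} hold.

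  For stationary Yang--Mills connections with an isolated singularity and $|\rF_A|\lesssim|z|^{-2}$, Yang \cite{Yang} obtained a logarithmic rate with an unspecified exponent, and a polynomial rate if the cone is integrable.
  Caniato and Parise \cite{CP} treat cones with an isolated singularity by a log-epiperimetric inequality.
  We know of no earlier rate for cones with non-isolated singularities or in the presence of bubbling.
\end{remark}

The next theorem shows that \eqref{Eq_P} is also necessary for polynomial convergence, and that the exponent $1/2$ cannot be improved.
Denote by $\dist_U(r)$ the infimum of $\sup|z||A-A_*|$ over all unitary isomorphisms $(E,H)\cong(E_*,H_*)$ on $\sigma^{-1}(U)\cap\{r/10\leq|z|\leq r\}$.

\begin{theorem}
  \label{Thm_Lower}
  Suppose that \eqref{Eq_P} fails.
  \begin{enumerate}
  \item There are an open set $U\Subset X$ and $N>0$ such that $\dist_U(r)\geq(-\log r)^{-N}$ for all small $r$.
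  \item If $Z=\emptyset$, then $\dist_{\P^{n-1}}(r)\geq c(-\log r)^{-1/2}$ for some $c>0$ and all small $r$.
  \end{enumerate}
\end{theorem}

\begin{remark}
  We do not know whether the factor $\log(-\log r)$ in the pointwise bound is needed when $Z\neq\emptyset$; the integral bound says that it is absent on average.
  The exponents $\alpha$ and $N$ are not computed.
\end{remark}

\begin{remark}
  For K\"ahler--Einstein metrics with quadratic curvature growth, Zhang \cite{Zhang} proved an algebraic criterion for polynomial convergence; see also \cite{ChSz}.
  For the HYM flow on a semistable bundle, the logarithmic growth of the metric was determined by Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} over curves, and by Lam \cite{Lam} when the graded sheaf is locally free.
  These works suggest the shape of our statements, but are not used in the proofs.
\end{remark}

From \cite{JSW} we take the idea of working with metrics and with a differential inequality for their logarithmic ratio.
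From \cite{CS1} we take the use of the filtration to build comparison metrics, which are cut off near $Z$.
In general $H$ does not stay at bounded distance from any conical metric, so we compare $H$ with its own dilate instead.
The mean square distance between the two decreases as the scale shrinks.
At any scale where it fails to decrease by a definite factor, we bound the distance by the energy of the second fundamental forms of the filtration.
A $C^0$ estimate then bounds the sum of these energies over all scales.

We end the introduction with two examples.
In both, $\sE$ is the reflexive extension of the pullback of a vector bundle on $\P^2$, so it carries an admissible HYM metric by Proposition~\ref{Prop_Existence}.

\begin{example}
  Let $\sQ$ be a stable bundle of rank two on $\P^2$ with $c_1=0$ and $c_2=3$; see \cite[Chapter II]{OSS}.
  Since $\chi(\sQ)=-1$, there is a non-split extension $0\to\sQ\to\sF\to\sO\to0$.
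  The bundle $\sF$ is semistable but not polystable, and $Z=\emptyset$.
  Every admissible HYM connection on the pullback of $\sF$ therefore converges to its tangent cone at exactly the rate $(-\log|z|)^{-1/2}$.
\end{example}

\begin{example}
  For $k\geq2$, let $\sE_k$ be the cokernel of $(z_1,z_2,z_3^k)\colon\sO_{\C^3}\to\sO_{\C^3}^{\oplus3}$; compare \cite[Section 5]{CS2}.
  Regard this map as a section of $\sigma^*(\sO(1)^{\oplus2}\oplus\sO(2))$ on $\hat B$, and let $\hat\sE$ be its cokernel.
  Put $p=[0:0:1]$.
  For $k=2$, the sheaf $\sF$ is a locally free extension of $\sI_p(2)$ by $\sO(2)$, and \eqref{Eq_P} fails.
  For $k\geq3$, we have $\sF=\sI_p(2)\oplus\sO(2)$, and \eqref{Eq_P} holds.
  In both cases the tangent cone is flat and energy bubbles along the $z_3$--axis.
  Away from this axis, the convergence is logarithmic for $k=2$ and polynomial for $k\geq3$.
\end{example}

\section{Reduction to a model bundle}

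\paragraph{Conventions and notation.}
Set $t:=-\log|z|$.
Unless stated otherwise, norms of forms and integrals refer to the cylindrical metric on $\C^n\setminus\{0\}=\R\times S^{2n-1}$.
With $\Delta$ the analyst's Laplacian, set
\[
  L:=|z|^2\Delta=\del_t^2-(2n-2)\del_t+\Delta_{S^{2n-1}}
  \quad\text{and}\quad
  \rK_H:=|z|^2\,i\Lambda\rF_H .
\]
The letters $c,C,N$ denote positive constants that may change from line to line.
They may depend on $A$ and on the number of derivatives taken, but not on the point or the scale.
The same applies to the constants implicit in $\lesssim$ and $O(\cdot)$.

Fix a smooth function $\vartheta\colon\R\to[0,1]$ with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$.
Fix a smooth function $\kappa$ of integral one which is positive on $(0,1)$ and zero elsewhere.
Let $\rho\colon X\to(0,1]$ be smooth and comparable to the distance from $Z$, with $|\nabla^k\rho|\lesssim\rho^{1-k}$; take $\rho=1$ if $Z=\emptyset$.
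Since $Z$ is algebraic of real codimension at least four, $\vol\{\rho\leq a\}\lesssim a^4$.
Set
\[
  W_\delta:=\{z\in\Omega: \rho\geq e^{-\delta t},\ t\geq1/\delta\}
  \quad\text{and}\quad
  \Omega_+:=\Omega\cap\{t>0\}.
\]
A tensor $x$ with values in a bundle built from $E_*$ is \emph{tame} if, on some $W_\delta$, for each $k$ there is an $N$ with $|\nabla_{A_*}^kx|\lesssim(t/\rho)^N$.
It is \emph{negligible} if $e^{\delta_0t}x$ is tame for some $\delta_0>0$.
A metric $H$ is tame if $H_*^{-1}H$ and its inverse are.
The product of a tame and a negligible tensor is negligible.
A negligible tensor is $O(e^{-2\delta t})$ on $W_\delta$ for all small $\delta$.

\medskip
The group $\C$ acts holomorphically on $E_*$ by
\[
  \Phi_\lambda(z,v):=(e^{-\lambda}z,\,e^{\lambda\mu_j}v)\quad\text{for }v\in E_{*,j}.
\]
This action preserves $H_*$, and $t\circ\Phi_\lambda=t+\operatorname{Re}\lambda$.
Fix a positive integer $q$ with $q\mu_j\in\Z$ for all $j$, so that $\Phi_{2\pi iq}$ is the identity.
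From now on, \emph{invariant} means invariant under $\Phi$.

\begin{prop}
  \label{Prop_Parallel}
  An $A_*$--parallel tensor over $\sigma^{-1}(U)\cap\{t\in I\}$, with $I$ an interval, extends to an invariant parallel tensor over $\sigma^{-1}(U)$.
  An invariant endomorphism of $E_*$ preserves the decomposition by slopes and descends to $X$.
  The algebra
  \[
    \fA:=\bigoplus_\mu\End(\sS_\mu)
  \]
  equals both the algebra of parallel endomorphisms and the algebra of invariant holomorphic endomorphisms of $E_*$ over $\Omega$.
  In particular, each $E_{*,j}$ is irreducible over $\Omega_+$.
\end{prop}

\begin{proof}
  Since $\Phi$ is holomorphic and unitary, it preserves $A_*$ and is given by parallel transport along the orbits.
  This proves the first assertion.
  The second holds because $\Phi_{2\pi i}$ acts on $E_{*,j}$ as $e^{2\pi i\mu_j}$ and the slopes differ by less than one.
  Thus an invariant holomorphic endomorphism is a sum of endomorphisms of the $\sS_\mu|_X$, and these extend across $Z$ by reflexivity.
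  Finally, a non-zero map between stable reflexive sheaves of equal slope is an isomorphism.
  By uniqueness of the metrics $h_j$ it is a multiple of an isometry, and hence parallel.
\end{proof}

We need the interior estimate for HYM metrics (see \cite[Theorem C.1]{JW}) with polynomial dependence on the $C^0$ bound.

\begin{prop}
  \label{Prop_Interior}
  Let $H$ be a HYM metric on a trivial holomorphic bundle over the unit ball, for a K\"ahler metric in a $C^\infty$--bounded family.
  If $M^{-1}\leq H\leq M$, then for each $k$ there is an $N$ with $|\nabla^kH|(0)\lesssim M^N$.
\end{prop}

\begin{proof}
  Set $\theta:=H^{-1}\del H$, so that $\delbar\theta=\rF_H$.
  The Bianchi identity and $\Lambda\rF_H=0$ give $\nabla^*\nabla\theta=\mathrm{Ric}*\theta$; hence, $\Delta|\theta|_H^2\geq-C|\theta|_H^2$.
  Moreover, $\Delta\tr H\gtrsim M^{-1}|\theta|_H^2$, so $|\theta|_H^2$ has integral $O(M^2)$ over the ball of radius $3/4$.
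  The mean value inequality yields $|\theta|_H\lesssim M$ on the ball of radius $1/2$.
  Rescale the ball of radius $c/M$ to unit size and make a constant change of frame.
  Then $H$ is $C^1$--close to the identity, and elliptic bootstrapping applies.
\end{proof}

\begin{prop}
  \label{Prop_Model}
  Over some $W_\delta$ there is a smooth isomorphism $E\cong E_*$ under which
  \[
    \delbar_A=\delbar_{A_*}+\beta+\beta'
    \quad\text{and}\quad
    |\log(H_*^{-1}H)|\lesssim t .
  \]
  The form $\beta$ is pulled back from $X$.
  It maps $E_{*,j}$ into the sum of the $E_{*,i}$ with $i<j$ and $\mu_i=\mu_j$, and $(E_*,\delbar_{A_*}+\beta)\cong\bigoplus_\mu\sigma^*\sG_\mu$.
  There is a $\delta_0>0$ such that, for each $k$ and suitable $N$,
  \[
    |\nabla_{A_*}^k\rF_{A_*}|+|\nabla_{A_*}^k\beta|+e^{\delta_0t}|\nabla_{A_*}^k\beta'|\lesssim\rho^{-N}.
  \]
\end{prop}

\begin{proof}
  We use repeatedly the \L ojasiewicz inequality: a continuous semialgebraic function on $X$ is $O(\rho^{-N})$ \cite[Section 2.6]{BCR}.

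  \setcounter{step}{0}
  \begin{step}
    Comparison of $\sE$ with $\sigma^*\sF$.
  \end{step}

  The line bundle $\sigma^*\sO(1)=\sO(-D)$ is relatively ample.
  After shrinking $B$, there is therefore a presentation
  \[
    \sigma^*\sV_1\xrightarrow{f}\sigma^*\sV_0\to\hat\sE\to0
  \]
  in which each $\sV_i$ is a sum of copies of a line bundle on $\P^{n-1}$.
  Give the $\sV_i$ their Fubini--Study metrics.
  With $f_0:=f|_D$, we have $f=\sigma^*f_0+O(e^{-t})$ together with all derivatives.
  The cokernel of $f_0$ is $\sF$, which is locally free of rank $\rk\sE$ over $X$.
  Hence the rank of $f_0$ over $X$ is the maximal rank of $f$, and its non-zero singular values are $\gtrsim\rho^N$.
  The same then holds for $f$ on $W_\delta$, for small $\delta$.

  Let $P$ and $P_0$ be the orthogonal projections onto $(\im f)^\perp\cong\sE$ and $(\im\sigma^*f_0)^\perp\cong\sigma^*\sF$.
  Writing them as contour integrals shows that each derivative of $P-P_0$ is $O(e^{-t}\rho^{-N})$.
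  Thus $P$ restricts to an isomorphism $\sigma^*\sF\to\sE$ over $W_\delta$.
  Under it, the Dolbeault operators $P_0\delbar$ and $P\delbar$ differ by a form whose derivatives are all $O(e^{-t}\rho^{-N})$.
  Here norms refer to the metric $H_0$ induced on $\sF|_X$ by $\sV_0$.

  \begin{step}
    Passage to the metric $H_*$.
  \end{step}

  Split the filtration $(\sF_j)$ orthogonally with respect to $H_0$.
  This identifies $\sF|_X$ smoothly with $\bigoplus\sQ_j$, and the Dolbeault operators differ by $\sum_{i<j}\beta_{ij}$, where $\beta_{ij}$ takes values in $\Hom(\sQ_j,\sQ_i)$.
  These forms are semialgebraic, so their derivatives are $O(\rho^{-N})$.

  For large $k$, the sheaves $\sQ_j^{**}(k)$ and $\sQ_j^*(k)$ are generated by global sections, and these are bounded with respect to $h_j$ by \cite[Theorem 2]{BS}.
  Hence $\rho^NH_0\lesssim h_j\lesssim\rho^{-N}H_0$ on $\sQ_j$.
  Apply Proposition~\ref{Prop_Interior} on balls of radius $c\rho^N$, in frames chosen among these sections and after a conformal change removing the Einstein constant.
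  It shows that all derivatives of $h_j$ are $O(\rho^{-N})$.
  So replacing $H_0$ by $\bigoplus h_j$ only costs powers of $\rho$.

  Passing from $\bigoplus\sigma^*h_j$ to $H_*$ multiplies the norm on $\Hom(\sQ_j,\sQ_i)$ by $e^{-(\mu_i-\mu_j)t}$.
  Let $\beta$ be the sum of the $\beta_{ij}$ with $\mu_i=\mu_j$.
  The other $\beta_{ij}$ have $\mu_i>\mu_j$ and so decay exponentially.
  The error from Step~1 becomes $O(e^{-(1-\mu_1+\mu_\ell)t}\rho^{-N})$, which decays because $\sF$ is optimal.
  These terms make up $\beta'$.

  \begin{step}
    The bound on $H$.
  \end{step}

  Off $D$, the standard generators of $\sigma^*\sV_0$ give holomorphic sections of $\sE$.
  They extend across $0$ by reflexivity, so they are bounded, and $H\lesssim e^{Nt}H_0$.
  In the same way, generators of a twist of $\hat\sE^*$ give a map $f'\colon\hat\sE\to\sigma^*\sV_2$ with $|f'x|\lesssim e^{Nt}|x|_H$.
  This map is fibrewise injective along $X\subset D$.
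  The singular value argument of Step~1, applied to $\sigma^*\sV_0\to\sigma^*\sV_2$, gives $|f'x|\gtrsim\rho^N|x|_{H_0}$ on $W_\delta$.
  Since $-\log\rho\leq\delta t$ there, the bound follows.
\end{proof}

Write $E_\diamond$ for the bundle $E_*$ with the holomorphic structure $\delbar_{A_*}+\beta$ and the metric $H$.
Write $A_H$ for its Chern connection.
The action $\Phi$ is holomorphic on $E_\diamond$, and $E_j:=E_{*,1}\oplus\dots\oplus E_{*,j}$ is an invariant holomorphic subbundle.
Corollary~\ref{Cor_Tame} will show that $A-A_H$ is negligible.

For small $\delta>0$, set $\chi:=\vartheta(e^{\delta t}\rho)$.
For large integers $T$, define
\[
  \av{f}_T:=\int\kappa(t-T)\,\chi f .
\]
The \emph{displacement} of $H$ and its size at scale $T$ are
\[
  s:=\log(H^{-1}\Phi_1^*H)
  \quad\text{and}\quad
  \eta(T):=\bigl(\av{|s|^2}_T+e^{-\delta T/2}\bigr)^{1/2}.
\]
Theorem~\ref{Thm_Main} will be deduced, with $\varepsilon^2$ comparable to $\eta$, from the following result.

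\begin{theorem}
  \label{Thm_Metric}
  If $\delta$ is small, then $\eta$ is decreasing for $T\geq T_0$, and the following hold.
  \begin{enumerate}
  \item $\sum_{T'=T_0}^T\eta(T')\lesssim\log T$; hence, $\eta(T)\lesssim T^{-1}\log T$.
  \item If $Z=\emptyset$, then $\eta(T)\lesssim T^{-1}$.
  \item If \eqref{Eq_P} holds, then $\eta(T)\lesssim e^{-cT}$.
  \end{enumerate}
\end{theorem}

\section{A priori \texorpdfstring{$C^0$}{C0} estimate}

The first task is to improve the bound on $H$ from Proposition~\ref{Prop_Model}.

\begin{prop}
  \label{Prop_C0}
  On some $W_\delta$ we have $|\log(H_*^{-1}H)|\lesssim\log(t/\rho)$.
\end{prop}

The proof rests on two inequalities.
Both hold whether $L$ and $\rK$ are formed with $\omega_0$ or with $\omega$, provided that gradients are measured accordingly.
The first is a form of the standard identity used in \cite{Simpson,JW,JSW}.
For a Hermitian endomorphism $x$, set
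\[
  \phi(x):=\sqrt{1+|x|^2}\quad\text{and}\quad w(x):=x/\phi(x).
\]

\begin{prop}
  \label{Prop_Inequality}
  Let $H_0$ and $H_1=H_0e^x$ be metrics on a holomorphic bundle.
  With $\nabla=\nabla_{H_0}$ and $K:=|\rK_{H_0}|_{H_0}+|\rK_{H_1}|_{H_1}$, we have
  \[
    L|x|^2\geq\frac{2|\nabla x|^2}{1+2|x|}-4K|x|
    \quad\text{and}\quad
    L\phi(x)\geq\frac13|\nabla w(x)|^2-2K .
  \]
\end{prop}

\begin{proof}
  Multiply $\rK_{H_1}-\rK_{H_0}=|z|^2i\Lambda\delbar(e^{-x}\del e^x)$ by $x$ and take the trace:
  \[
    \tfrac12L|x|^2=2\Bigl\langle\frac{1-e^{-\ad_x}}{\ad_x}\del x,\del x\Bigr\rangle-2\tr\bigl((\rK_{H_1}-\rK_{H_0})x\bigr).
  \]
  The last trace is at most $K|x|$, because $x$ is self-adjoint for both metrics.
  Let $\nabla'x$ and $\nabla''x$ be the components of $\nabla x$ along and orthogonal to $x$.
  Since $(1-e^{-y})/y\geq(1+|y|)^{-1}$, the first term on the right is at least $|\nabla'x|^2+(1+2|x|)^{-1}|\nabla''x|^2$.
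  This gives the first inequality, and also
  \[
    L\phi\geq\phi^{-3}|\nabla'x|^2+\tfrac13\phi^{-2}|\nabla''x|^2-2K .
  \]
  The second follows from $|\nabla w|^2=\phi^{-6}|\nabla'x|^2+\phi^{-2}|\nabla''x|^2$.
\end{proof}

\begin{prop}
  \label{Prop_MeanValue}
  Let $v$ be a smooth function on $\{t\geq t_1,\ \rho\geq a\}$, where $t_1\geq1$, with $0\leq v\leq Mt^2$ and $Lv\geq-\epsilon$.
  If $t(z)\geq t_1+1$ and $\rho(z)\geq4a$, then
  \[
    v(z)\lesssim\int_{\rho\geq a}\kappa(t-t_1)\,v+\epsilon\,t(z)+M\,t(z)^3a^2\rho(z)^{-2n}.
  \]
\end{prop}

\begin{proof}
  In this proof, derivatives and integrals are Euclidean.
  The Green's function $G$ of $B$ with pole $z$ satisfies $0\leq G(y)\lesssim|y-z|^{2-2n}$ and $|\nabla G(y)|\lesssim|y-z|^{1-2n}$.
  Multiply $\Delta v\geq-\epsilon|y|^{-2}$ by $\vartheta(3(t-t_1))\,\vartheta(\rho/a)\,G$ and integrate by parts.
  The pole contributes $v(z)$.
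  The origin contributes nothing, since $v\leq Mt^2$.
  The right-hand side contributes $\epsilon\int G|y|^{-2}\lesssim\epsilon\,t(z)$.

  The terms in which the first cut-off is differentiated and the second is not are $\lesssim|y|^{-2n}\kappa(t-t_1)v$.
  The remaining terms are supported in $\{a\leq\rho\leq2a\}$, where $|y-z|\gtrsim\rho(z)\max\{|y|,|z|\}$.
  They are therefore
  \[
    \lesssim Mt^2a^{-2}\rho(z)^{-2n}|y|^{-2}\max\{|y|,|z|\}^{2-2n}.
  \]
  Integrating and using $\vol\{\rho\leq2a\}\lesssim a^4$ gives the last term of the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_C0}]
  Here we use $\omega$ and the holomorphic structure $\delbar_A$, so that $\rK_H=0$.
  For $\Gamma\geq1$, set $Y:=\bigoplus_j\Gamma^{2j}H_{*,j}$.
  Replacing $H_*$ by $Y$ does not change the Chern connection of $\delbar_{A_*}$.
  It multiplies the norm of $\beta$ by at most $\Gamma^{-1}$, and that of $\beta'$ by at most $\Gamma^\ell$.
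  Hence, wherever $\Gamma^\ell e^{-\delta_0t}\leq1$,
  \[
    |\rK_Y|_Y\lesssim\rho^{-N}\bigl(\Gamma^{-1}+\Gamma^\ell e^{-\delta_0t}+e^{-2t}\bigr).
  \]

  Given $z\in W_\delta$, put $R:=t(z)/\rho(z)$ and
  \[
    a:=R^{-2n},\qquad\Gamma:=R^{N_1},\qquad t_1:=N_2\log R .
  \]
  Choose first $N_1$ and then $N_2$ large, independently of $z$.
  Then $\{t\geq t_1,\ \rho\geq a\}$ lies in the domain of Proposition~\ref{Prop_Model}, and $|\rK_Y|\leq1/R$ on this set.
  There the function $v:=\phi(\log Y^{-1}H)$ satisfies $v\lesssim t+\log\Gamma\lesssim t$, and $Lv\geq-2/R$ by Proposition~\ref{Prop_Inequality}.

  If $t(z)\leq t_1+1$, the assertion at $z$ is contained in Proposition~\ref{Prop_Model}.
  Otherwise, Proposition~\ref{Prop_MeanValue} gives $v(z)\lesssim t_1+1\lesssim\log R$.
  Since also $|\log(H_*^{-1}Y)|\lesssim\log R$, the assertion follows from the triangle inequality for the distance $|\log(H_0^{-1}H_1)|$ between metrics.
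\end{proof}

\begin{cor}
  \label{Cor_Tame}
  The metric $H$ is tame.
  The difference $A-A_H$ is negligible, and so is $\rK_H$ when computed on $E_\diamond$ with respect to $\omega_0$.
\end{cor}

\begin{proof}
  Consider a cylindrical ball of radius $c\rho^N$ about a point of $W_\delta$, rescaled to unit size.
  By Proposition~\ref{Prop_Model}, in a suitable $H_*$--unitary frame $\delbar_A$ is $C^k$--close to the trivial operator.
  The integrability theorem \cite[Section 2.2.2]{DK} provides a holomorphic frame that is $C^k$--close to this frame.
  Proposition~\ref{Prop_Interior}, with $M=(t/\rho)^N$, now shows that $H$ is tame.
  The other assertions follow because $\beta'$ and $|z|^{-2}(\omega-\omega_0)$ are negligible.
\end{proof}

\section{A priori estimates for the displacement}

From now on, $L$ and $\rK$ are formed with $\omega_0$.
Norms and covariant derivatives use $(H_*,A_*)$ on $E_*$ and $(H,A_H)$ on $E_\diamond$.
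The number $\delta$ is fixed, small enough for the finitely many uses made of it below, and $T$ is a large integer.

Let $\psi$ be the solution of $\psi''+(2n-2)\psi'=\kappa(t)-\kappa(t-1)$ that vanishes for $t\leq0$.
Since $\psi'+(2n-2)\psi=\int_{t-1}^t\kappa$, it is positive for $t>0$ and is a multiple of $e^{-(2n-2)t}$ for $t\geq2$.
Set
\[
  [f]_T:=\int\psi(t-T)\,\chi f .
\]
If $f$ is tame and $|f|\lesssim t^2$, then
\begin{equation}
  \label{Eq_Green}
  [Lf]_T=\av{f}_T-\av{f}_{T+1}+O(e^{-\delta T})=\av{f-f\circ\Phi_1}_T+O(e^{-\delta T}).
\end{equation}
To see this, integrate by parts.
The first two derivatives of $\chi$ are $O(e^{2\delta t})$, and they are supported in a set whose cross-section has volume $O(e^{-4\delta t})$.
If $f$ is tame and supported in $\{\rho\geq2e^{-\delta T}\}$, then \eqref{Eq_Green} holds without error terms and without the assumption $|f|\lesssim t^2$.

\begin{prop}
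  \label{Prop_Comparison}
  Let $H_0$ and $H_1=H_0e^x$ be tame metrics on $E_\diamond$ with $\rK_{H_0}$ and $\rK_{H_1}$ negligible.
  Then
  \begin{gather*}
    \av{|x|^2}_T-\av{|x|^2}_{T+1}\geq c\,[|\nabla_{H_0}x|^2]_T-Ce^{-\delta T},\\
    |x|^2\lesssim\av{|x|^2}_T+e^{-\delta T}\quad\text{on }\supp\chi\cap\{t\geq T+1\}.
  \end{gather*}
  In particular, $x$ is bounded on $\supp\chi$ for large $t$, and $\sum_T[|\nabla_{H_0}x|^2]_T<\infty$.
\end{prop}

\begin{proof}
  Choose $\delta_1$ such that, on $W_{\delta_1}$, we have $|x|\lesssim t$ and both $\rK_{H_i}$ are $O(e^{-2\delta_1t})$.
  We may assume $\delta\ll\delta_1$.
  Proposition~\ref{Prop_Inequality} and \eqref{Eq_Green} give the first inequality with $|\nabla x|^2/(1+2|x|)$ in place of $|\nabla x|^2$.
  Hence $\av{|x|^2}_{T'}\leq\av{|x|^2}_T+Ce^{-\delta T}$ for $T'\geq T$.

  It therefore suffices to prove the second inequality for $T+1\leq t\leq T+2$.
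  Apply Proposition~\ref{Prop_MeanValue} to $v=|x|^2$ with $t_1=T$ and $a=e^{-\delta_1T}$.
  The integral occurring there is at most $\av{|x|^2}_T+CT^2e^{-4\delta T}$, and the other terms are $O(e^{-\delta T})$.
  Thus $x$ is bounded, and the first inequality follows as stated.
\end{proof}

This applies to the pairs $(H,\Phi_\lambda^*H)$, uniformly for $|\lambda|\leq1$.
For $\lambda=1$ it gives
\begin{gather}
  \label{Eq_Monotone}
  \eta(T)^2-\eta(T+1)^2\gtrsim[|\nabla s|^2]_T+e^{-\delta T/2},\\
  \label{Eq_Sup}
  |s|\lesssim\eta(T-1)\quad\text{on }\supp\chi\cap\{t\geq T\}.
\end{gather}
In particular, $\eta$ is eventually decreasing.
Note also that $e^{-\delta T}=o(\eta(T)^3)$.

Let $\pi_j$ be the $H$--orthogonal projection onto $E_j$, and set
\[
  b:=\sum_j|\delbar\pi_j|^2
  \quad\text{and}\quad
  f_j:=\log\bigl(\det H|_{E_j}\big/\det H_*|_{E_j}\bigr).
\]

\begin{prop}
  \label{Prop_ChernWeil}
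  We have
  \begin{equation}
    \label{Eq_ChernWeil}
    \av{f_j-f_j\circ\Phi_1}_T=2[|\delbar\pi_j|^2]_T+O(e^{-\delta T}).
  \end{equation}
  Moreover, $[b]_T\lesssim\eta(T)$ and $\sum_{T'=T_0}^T[b]_{T'}\lesssim\log T$.
\end{prop}

\begin{proof}
  Since $\beta$ is strictly triangular, it does not change the holomorphic structure of $\det E_j$.
  The Chern--Weil formula for a holomorphic subbundle thus reads $Lf_j=2|\delbar\pi_j|^2-2\tr(\pi_j\rK_H)$.
  Now \eqref{Eq_Green} gives \eqref{Eq_ChernWeil}.
  The bound on $[b]_T$ follows from $|f_j-f_j\circ\Phi_1|\lesssim|s|$.
  Finally, the sum telescopes, and $\av{|f_j|}_T\lesssim\av{\log(t/\rho)}_T\lesssim\log T$ by Proposition~\ref{Prop_C0}.
\end{proof}

By Theorem~\ref{Thm_CS} and Corollary~\ref{Cor_Tame}, every sequence $T\to\infty$ has a subsequence with the following property.
There are isometries $\gamma_T\colon(E_*,H_*)\to(E_\diamond,\Phi_T^*H)$, defined on an exhaustion of $\Omega$, under which $\Phi_T^*A_H$ converges to $A_*$ in $C^\infty_\loc$.
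We call this a \emph{blow-up sequence}.
Objects depending on $T$ are said to converge if they do so after pulling back by $\Phi_T$ and identifying the bundles by $\gamma_T$.
We pass to further subsequences without comment.

\begin{prop}
  \label{Prop_Action}
  We have $\eta(T)\to0$.
  Along every blow-up sequence, the action $\Phi$ on $E_\diamond$ converges in $C^\infty_\loc$ to the action $\Phi$ on $E_*$.
\end{prop}

\begin{proof}
  Set $s_\lambda:=\log(H^{-1}\Phi_\lambda^*H)$.
  By Proposition~\ref{Prop_Comparison}, the action is locally uniformly bounded along a blow-up sequence.
  It is holomorphic in $(\lambda,z)$, so it converges smoothly to a holomorphic action $\Phi'$ on $E_*$.
  The generators of $\Phi'$ and $\Phi$ differ by an endomorphism $u$.
  The limit of $s_\lambda$ is $\lambda u+\bar\lambda u^*+O(|\lambda|^2)$, and it is parallel because $\sum_T[|\nabla s_\lambda|^2]_T<\infty$.
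  Hence $u$ is parallel and $\Phi'_\lambda=\Phi_\lambda e^{\lambda u}$.
  Both actions have period $2\pi iq$, so $u$ is diagonalisable with real eigenvalues.

  By Proposition~\ref{Prop_ChernWeil}, there is a blow-up sequence with $[b]_T\to0$.
  Along it, the $\pi_j$ converge in $W^{1,2}_\loc(\Omega_+)$ to the projections onto a flag of parallel subbundles $E_j'$.
  These are preserved by $\Phi'$ and by $\Phi$, and hence by $u$.
  Since $A_*$ is a sum of $\ell$ irreducible connections, the $\ell$ quotients $E_j'/E_{j-1}'$ are irreducible.
  So $u$ acts on each of them by a scalar.
  The functions $f_j\circ\Phi_1-f_j$ are bounded and converge almost everywhere to the constant $2\tr(u|_{E_j'})$, which vanishes by \eqref{Eq_ChernWeil}.
  All the scalars are therefore zero, and $u=0$.

  By bounded convergence, $\eta(T)\to0$ along this sequence, and by monotonicity along every sequence.
  For an arbitrary blow-up sequence it follows that $e^u$ is unitary.
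  Since $u$ is diagonalisable with real eigenvalues, $u=0$.
\end{proof}

The next result constructs almost parallel maps from the cone to $E_\diamond$.

\begin{prop}
  \label{Prop_Frames}
  There are uniformly bounded sections $g_T$ of $\Hom(E_*,E_\diamond)$ over $\supp\chi\cap\{t\geq T\}$ such that $\Phi_T^*(g_T^*g_T)\to1$ in $L^2_\loc(\Omega_+)$ and
  \[
    [|\nabla g_T|^2]_T\lesssim[b]_T+o(\eta(T)).
  \]
  In particular, $[|\nabla g_T|^2]_T\lesssim\eta(T)$.
\end{prop}

\begin{proof}
  Let $H_j=H_{*,j}e^{x_j}$ be the metric induced by $H$ on $E_j/E_{j-1}=E_{*,j}$.
  By the Gauss--Codazzi equations, $|\rK_{H_j}|\lesssim b+|\rK_H|$.
  Fix a ball $B'\Subset\Omega_+$.
  By the intermediate value theorem, there is a constant $c_j=c_j(T)$ such that $w_j:=w(x_j-c_j)$ satisfies $\int_{\Phi_T(B')}\tr w_j=0$.
  Proposition~\ref{Prop_C0} gives $|c_j|\lesssim\log T$.

  The function $y:=|x_j-c_j|$ is the distance between $H_j$ and the invariant metric $e^{c_j}H_{*,j}$.
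  Hence $|y-y\circ\Phi_1|\lesssim|s|$.
  By convexity of $\sqrt{1+y^2}$, the function $\phi_j:=\phi(x_j-c_j)$ satisfies $\phi_j-\phi_j\circ\Phi_1\lesssim|w_j||s|$.
  Proposition~\ref{Prop_Inequality} and \eqref{Eq_Green} now give
  \begin{equation}
    \label{Eq_W}
    [|\nabla_{A_*}w_j|^2]_T\lesssim[b]_T+\eta(T)\av{|w_j|^2}_T^{1/2}+e^{-\delta T}.
  \end{equation}
  Since $|w_j|\leq1$, the right-hand side tends to zero.
  Every limit of $\Phi_T^*w_j$ in $L^2_\loc(\Omega_+)$ is thus parallel.
  It is a scalar by Proposition~\ref{Prop_Parallel}, and it vanishes by the choice of $c_j$.
  Therefore $\av{|w_j|^2}_T\to0$, and the right-hand side of \eqref{Eq_W} is $[b]_T+o(\eta(T))$.

  Let $\iota_j\colon E_{*,j}\to E_j\cap E_{j-1}^\perp$ be the $H$--orthogonal lift.
  It is an isometry for $H_j$, and its covariant derivative with respect to $H_j$ and $H$ is $O(\sqrt b)$.
  Define
  \[
    g_T:=\sum_j\bigl(1-\vartheta(|x_j-c_j|)\bigr)\,e^{-c_j/2}\iota_j .
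  \]
  On the support of the $j$th term we have $|x_j-c_j|\leq2$.
  There the metrics $e^{-c_j}H_j$ and $H_{*,j}$ are uniformly equivalent, and their Chern connections differ by $O(|\nabla w_j|)$.
  Hence $g_T$ is bounded and $|\nabla g_T|^2\lesssim b+\sum_j|\nabla w_j|^2$.
  Finally, $g_T^*g_T\to1$ because $w_j\to0$.
\end{proof}

We make such maps invariant by averaging.
Set $\chi_T:=\vartheta(e^{\delta T}\rho/2)$; note that $\chi=1$ on $\supp\chi_T\cap\{t\geq T\}$.
For a section $g$ of a bundle built from $E_*$ and $E_\diamond$, defined over $\supp\chi\cap\{T+1\leq t\leq T+2\}$, set
\[
  \Av_Tg:=\frac{\chi_T}{2\pi q}\int_{\C/2\pi iq\Z}\Phi_\lambda^*\bigl(\kappa(t-T-1)\,g\bigr)\,\rd\lambda ,
\]
where $\rd\lambda$ is the area measure.

\begin{prop}
  \label{Prop_Average}
  If $x$ is an invariant tensor supported in $\supp\chi_T$, then $[|x|^2]_T$, $\av{|x|^2}_T$ and $\av{|x|^2}_{T+1}$ are uniformly comparable.
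  The section $\Av_Tg$ is invariant, it is $O(\sup|g|)$ on $\{T\leq t\leq T+2\}$, and
  \[
    [|\delbar\Av_Tg|^2]_T\lesssim\av{|\delbar g|^2}_{T+1}+e^{-\delta T}\sup|g|^2 .
  \]
  On $\{\chi_T=1,\ T\leq t\leq T+2\}$, $|\delbar\Av_Tg|$ is bounded by a constant times the supremum of $|\delbar g|$ along the orbit.
  If $g$ converges along a blow-up sequence to a parallel section, in $L^2_\loc$, $C^0_\loc$ or $C^\infty_\loc$, then $\Av_Tg$ converges in the same sense to the same limit.
\end{prop}

\begin{proof}
  On $\supp\chi_T\cap\{t\geq T\}$, the norm of an invariant tensor changes by a bounded factor under $\Phi_\lambda$ for bounded $\lambda$.
  By \eqref{Eq_Sup} it changes by at most $e^{C\eta(T-1)}$ under $\Phi_1$.
  This factor tends to one, while $\psi$ decays exponentially, which proves the first assertion.

  The operator $\delbar$ commutes with $\Phi_\lambda^*$.
  Since $\Av_Tg$ is invariant under a holomorphic action, $\delbar\Av_Tg$ vanishes along the orbits.
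  In the orthogonal directions $\delbar t$ vanishes, so the derivative of $\kappa$ does not contribute.
  Thus $|\delbar\Av_Tg|$ is bounded by the average of $|\Phi_\lambda^*\delbar g|$ plus a term involving $\delbar\chi_T$.
  The estimates follow, since $\int_{S^{2n-1}}|\nabla\chi_T|^2\lesssim e^{-2\delta T}$.
  The last assertion follows from Propositions~\ref{Prop_Action} and~\ref{Prop_Parallel}.
\end{proof}

The following is the main step in the proof of Theorem~\ref{Thm_Metric}.

\begin{prop}
  \label{Prop_Key}
  Consider a blow-up sequence with $\eta(T+1)/\eta(T-1)\to1$.
  \begin{enumerate}
  \item The sections $s/\eta(T)$ converge in $L^2_\loc(\Omega_+)$ to a Hermitian $\xi\in\fA$ whose largest eigenvalue is positive.
  \item Let $g_T$ be invariant sections of $\Hom(E_*,E_\diamond)$ which are supported in $\supp\chi_T$, are uniformly bounded on $\{T\leq t\leq T+2\}$, and converge in $L^2_\loc(\Omega_+)$ to an invertible element of $\fA$.
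    Then $\liminf\,[|\delbar g_T|^2]_T/\eta(T)>0$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Write $\eta=\eta(T)$.
  By \eqref{Eq_Sup}, $s/\eta$ is bounded on $\supp\chi\cap\{t\geq T\}$.
  By \eqref{Eq_Monotone}, $[|\nabla s|^2]_T+e^{-\delta T/2}=o(\eta^2)$.
  Hence $s/\eta$ converges to a parallel Hermitian endomorphism $\xi$.
  Since $\av{|s|^2}_T/\eta^2\to1$, bounded convergence shows that $\xi\neq0$.
  We have $\tr s=f_\ell\circ\Phi_1-f_\ell$ and $\pi_\ell=1$, so \eqref{Eq_ChernWeil} gives $\tr\xi=0$.
  This proves (1).

  Let $\Pi\in\fA$ be the projection onto the top eigenspace of $\xi$, and let $g_\infty$ be the limit of $g_T$.
  Set $g:=g_Tg_\infty^{-1}\Pi$.
  This section is invariant, converges to $\Pi$, and satisfies $|\delbar g|\lesssim|\delbar g_T|$.
  By invariance and bounded convergence,
  \[
    \av{|g|^2}_{T+1}-\av{|g|^2}_T=\av{\tr((e^s-1)gg^*)}_T=\eta\,\bigl(\vol(S^{2n-1})\tr(\xi\Pi)+o(1)\bigr).
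  \]

  On the other hand, $\nabla^*\nabla=2\delbar^*\delbar+i\Lambda\rF$ in the Euclidean metric.
  Integrating $\langle\delbar^*\delbar g,g\rangle$ by parts against a function of $|z|$ produces no cross term, because $\delbar g$ vanishes along the orbits.
  Therefore
  \[
    [L|g|^2]_T=2[|\nabla g|^2]_T-4[|\delbar g|^2]_T+O(e^{-\delta T}).
  \]
  By \eqref{Eq_Green}, $\av{|g|^2}_{T+1}-\av{|g|^2}_T\lesssim[|\delbar g_T|^2]_T+e^{-\delta T}$.
  Since $\tr(\xi\Pi)>0$, this proves (2).
\end{proof}

\section{Proof of Theorem~\ref{Thm_Metric}}

Monotonicity of $\eta$ is contained in \eqref{Eq_Monotone}.
We prove the three estimates in the order (1), (3), (2).

\setcounter{step}{0}
\begin{step}
  We have $\sum_{T'=T_0}^T\eta(T')\lesssim\log T$.
\end{step}

We claim that there are $c,C>0$ such that, for all large $T$,
\begin{equation}
  \label{Eq_Recursion}
  \eta(T+1)\leq(1-c)\,\eta(T-1)+C[b]_T .
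\end{equation}
If not, there is a blow-up sequence with $\eta(T+1)/\eta(T-1)\to1$ and $[b]_T=o(\eta(T))$.
The sections $g_T$ of Proposition~\ref{Prop_Frames} then satisfy $[|\nabla g_T|^2]_T=o(\eta(T))$ and converge to a unitary element of $\fA$.
By Proposition~\ref{Prop_Average}, the sections $\Av_Tg_T$ contradict Proposition~\ref{Prop_Key}(2).
Summing \eqref{Eq_Recursion} and using Proposition~\ref{Prop_ChernWeil} proves the assertion.
Since $\eta$ is decreasing, it follows that $\eta(T)\lesssim T^{-1}\log T$.

\begin{step}
  If \eqref{Eq_P} holds, then $\eta(T+1)\leq(1-c)\,\eta(T-1)$ for all large $T$.
\end{step}

Isomorphisms $\sS_\mu\cong\sG_\mu^{**}$ give an invariant holomorphic isomorphism $\iota\colon E_*\to E_\diamond$.
Being algebraic, $\iota$ and $\iota^{-1}$ are tame.
Thus $\iota_*H_*$ is a tame metric on $E_\diamond$ with $\rK=0$.
By Proposition~\ref{Prop_Comparison}, $\iota$ and $\iota^{-1}$ are bounded with respect to $H$ on $\supp\chi$.
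Along any blow-up sequence, $\iota$ therefore converges to an invertible invariant holomorphic endomorphism of $E_*$, which lies in $\fA$.
The sections $g_T:=\chi_T\iota$ satisfy $[|\delbar g_T|^2]_T\lesssim e^{-2\delta T}=o(\eta(T))$.
By Proposition~\ref{Prop_Key}(2), there is no sequence with $\eta(T+1)/\eta(T-1)\to1$.
This proves the assertion, and hence (3).

\begin{step}
  If $Z=\emptyset$, then $\eta(T-1)^2-\eta(T+1)^2\gtrsim\eta(T-1)^3$ for all large $T$.
\end{step}

This inequality says that $1/\eta$ increases by a definite amount every two steps, so it implies (2).
Suppose that it fails, and write $\eta=\eta(T)$.
Then there is a blow-up sequence with $\eta(T+1)/\eta(T-1)\to1$ and, by \eqref{Eq_Monotone}, with $[|\nabla s|^2]_T=o(\eta^3)$.
Let $\xi$ and $\Pi$ be as in Proposition~\ref{Prop_Key} and its proof.

By Proposition~\ref{Prop_Action}, $s\to0$ smoothly.
The identity $|z|^2i\Lambda\delbar(e^{-s}\del e^s)=\rK_{\Phi_1^*H}-\rK_H$ is thus a linear elliptic equation for $e^s-1$ with bounded coefficients and a negligible right-hand side.
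By \eqref{Eq_Sup} and interior estimates, $s/\eta\to\xi$ locally uniformly on $\Omega_+$.
Hence $\bar s:=\Av_T(s/\eta)$ converges locally uniformly to $\xi$, and $[|\delbar\bar s|^2]_T=o(\eta)$.

Let $P$ be the spectral projection of $\bar s$ for the eigenvalues near the largest eigenvalue of $\xi$.
It is smooth and invariant, and it converges to $\Pi$.
Its expression as a contour integral gives $|\delbar P|\lesssim|\delbar\bar s|$ on $\{T\leq t\leq T+1\}$.
By Proposition~\ref{Prop_Average},
\[
  [|\delbar P|^2]_T=o(\eta).
\]

Set $E_+:=\im P$ and $p:=\rk E_+$.
The bundle $\im\Pi$ is a sum of cones over stable bundles.
Its determinant is therefore flat and has a non-zero parallel section $\tau_\infty$ over $\C^n\setminus\{0\}$.
Transplant $\tau_\infty$ to $\Lambda^pE_\diamond$ by $\gamma_T$, average it, and apply $\Lambda^pP$.
For large $T$, the result is a nowhere vanishing invariant section $\tau$ of $\det E_+$.

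Write $\nabla\tau=\theta\otimes\tau+\mathrm{II}$ with $\mathrm{II}\perp\tau$.
Then $|\mathrm{II}^{0,1}|\lesssim|\delbar P||\tau|$.
With $\pi_+$ the orthogonal projection onto $E_+$, the Gauss equation for $\det E_+$ gives
\[
  |z|^2i\Lambda\,\rd\theta=\tr(\pi_+\rK_H)+\bigl(|\mathrm{II}^{0,1}|^2-|\mathrm{II}^{1,0}|^2\bigr)/|\tau|^2 .
\]
Moreover, $\theta=\del\log|\tau|^2+\theta^{0,1}-\overline{\theta^{0,1}}$.
Since $\tau$ is invariant, $\theta^{0,1}$ vanishes along the orbits.
So $\Lambda\rd\theta^{0,1}$ integrates to zero against functions of $|z|$, and
\[
  [L\log|\tau|^2]_T\geq-C[|\delbar P|^2]_T-Ce^{-\delta T}=-o(\eta).
\]
By \eqref{Eq_Green}, $\av{\log|\tau|^2}_{T+1}-\av{\log|\tau|^2}_T\leq o(\eta)$.
However, by invariance this difference equals
\[
  \av{\log\det(\pi_+e^s|_{E_+})}_T=\eta\,\bigl(\vol(S^{2n-1})\tr(\xi\Pi)+o(1)\bigr),
\]
and $\tr(\xi\Pi)>0$.
This contradiction finishes the proof.
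\qed

\section{Proof of Theorem~\ref{Thm_Main}}

We may enlarge $U$ so that it is connected with smooth, possibly empty, boundary.
Choose an open set $U'$ with $U\Subset U'\Subset X$.
Constants may now depend on $U$ and $U'$.

\setcounter{step}{0}
\begin{step}
  There are isometries $u_T\colon E_*\to E_\diamond$ over $\sigma^{-1}(\bar U)\cap\{T+2\leq t\leq T+5\}$ with $\|\nabla u_T\|_{C^k}\lesssim\eta(T)^{1/2}$ for each $k$.
\end{step}

Work on $\sigma^{-1}(U')\cap\{T+1<t<T+6\}$, with the Euclidean metric rescaled by $e^{2T}$.
By Theorem~\ref{Thm_CS}, the curvature $\rF$ of $\Hom(E_*,E_\diamond)$ is uniformly bounded there, together with all its derivatives.
Since $\rd^*\rF$ is a first derivative of $\Lambda\rF$, it is negligible.

Let $\tilde g$ solve $\nabla^*\nabla\tilde g=0$ with the same boundary values as the section $g_T$ of Proposition~\ref{Prop_Frames}.
The Dirichlet principle, Kato's inequality and the Poincar\'e inequality give
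\[
  \|\nabla\tilde g\|_{L^2}+\|\tilde g-g_T\|_{L^2}\lesssim\|\nabla g_T\|_{L^2}\lesssim\eta(T)^{1/2}.
\]
By the maximum principle, $\tilde g$ is bounded.
Commuting derivatives yields
\[
  \nabla^*\nabla(\nabla\tilde g)=\rF*\nabla\tilde g+(\rd^*\rF)*\tilde g .
\]
Interior estimates now give $\|\nabla\tilde g\|_{C^k}\lesssim\eta(T)^{1/2}$ on the smaller domain.
Since $\tilde g^*\tilde g\to1$ in $L^2$, it also converges uniformly there.
Take $u_T:=\tilde g(\tilde g^*\tilde g)^{-1/2}$.

\begin{step}
  The isometries $u_T$ can be glued.
\end{step}

On the overlap of their domains, $h:=u_T^{-1}u_{T+1}$ is a unitary automorphism of $E_*$ with $\|\nabla h\|_{C^k}\lesssim\eta(T)^{1/2}$.
Up to the action of $\Phi_T$, this overlap does not depend on $T$.
By the Poincar\'e inequality for $\nabla_{A_*}$ on it, followed by a polar decomposition, there is a parallel unitary $h_0$ with $\|h-h_0\|_{C^k}\lesssim\eta(T)^{1/2}$.
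By Proposition~\ref{Prop_Parallel}, $h_0$ extends to a parallel automorphism over $\sigma^{-1}(\bar U)$.

Replace $u_{T+1}$ by $u_{T+1}h_0^{-1}$; this does not affect the estimates of Step~1.
Doing so inductively in $T$, we may assume that $h_0=1$ at every stage.
On $\{T+3\leq t\leq T+4\}$, use the isometry $u_T\exp(\vartheta(t-T-2)\log h)$, which interpolates between $u_T$ and $u_{T+1}$.
These pieces form one smooth isometry.
Under it, all derivatives of $A_H-A_*$ are $O(\eta(T)^{1/2})$ on $\{T+3\leq t\leq T+4\}$.

Finally, $A-A_H$ is negligible and $\eta(T)\geq e^{-\delta T/4}$, so the same bounds hold for $A-A_*$.
Theorem~\ref{Thm_Main} thus follows from Theorem~\ref{Thm_Metric}, with $\varepsilon(r):=\eta(\lfloor-\log r\rfloor-3)^{1/2}$.
\qed

\section{Proof of Theorem~\ref{Thm_Lower}}

Given $r$, choose an integer $T$ with $\{T+1\leq t\leq T+2\}\subset\{r/10\leq|z|\leq r\}$.
Since $A-A_H$ is negligible, we may replace $A$ by $A_H$.
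Suppose that $u_T\colon E_*\to E_\diamond$ are isometries over $\sigma^{-1}(U)\cap\{T+1\leq t\leq T+2\}$ with $\sup|\nabla u_T|\to0$.
Along a blow-up sequence, they converge locally uniformly to a parallel unitary map.
By Proposition~\ref{Prop_Average}, applied over $U$, so do the maps $\bar u_T:=\Av_Tu_T$, and
\begin{equation}
  \label{Eq_UBar}
  |\delbar\bar u_T|\lesssim\sup|\nabla u_T|\quad\text{on }\{T\leq t\leq T+2\}.
\end{equation}
Invariant sections of $\Hom(E_*,E_\diamond)$ are the same as smooth sections over $X$ of the reflexive sheaf
\[
  \mathscr{H}:=\bigoplus_\mu\mathscr{H}\!om(\sS_\mu,\sG_\mu^{**}).
\]

\begin{proof}[Proof of (1)]
  On a smooth projective variety of dimension at least two, a reflexive sheaf has vanishing $H^1$ after a sufficiently negative twist (the Enriques--Severi lemma).
  Its restriction to a general hypersurface is again reflexive.
  Hence there is a smooth complete intersection curve $\Sigma\subset X$ for which $H^0(\mathscr{H})\to H^0(\mathscr{H}|_\Sigma)$ is onto.

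  No holomorphic section of $\mathscr{H}|_\Sigma$ is invertible.
  Indeed, such a section would extend to maps $\sS_\mu\to\sG_\mu^{**}$ whose determinants are non-zero sections of line bundles of degree zero.
  These maps would be isomorphisms outside codimension two, and hence everywhere, so \eqref{Eq_P} would hold.

  Let $U\Subset X$ be a neighbourhood of $\Sigma$, and suppose that $\sup|\nabla u_T|\lesssim T^{-N}$ along a sequence.
  By Proposition~\ref{Prop_C0} and \eqref{Eq_UBar}, there is an $N_0$, independent of $N$, such that over $\Sigma$ and with respect to the fixed metrics $h_j$,
  \[
    |\bar u_T^{-1}|\lesssim T^{N_0}\quad\text{and}\quad|\delbar\bar u_T|\lesssim T^{N_0-N}.
  \]
  By elliptic theory on the compact curve $\Sigma$, the section $\bar u_T$ is uniformly within $O(T^{N_0-N})$ of a holomorphic section of $\mathscr{H}|_\Sigma$.
  If $N>2N_0$, this section is invertible for large $T$, which is a contradiction.
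\end{proof}

\begin{proof}[Proof of (2)]
  Now $\mathscr{H}$ is a vector bundle on $\P^{n-1}$.
  Set $d:=\dim\fA$, and let $\nu(T)$ be the $d$th min-max value of the quotient $\av{|\delbar g|^2}_T/\av{|g|^2}_T$ on invariant sections.
  It is the $d$th eigenvalue of $\delbar^*\delbar$ on $\mathscr{H}$, for the metric obtained by averaging along the orbits.

  Along a blow-up sequence, the averages of the isometries $\gamma_T$ identify these operators with operators converging smoothly to $\delbar^*\delbar$ on $\bigoplus_\mu\mathscr{E}nd(\sS_\mu)$.
  The kernel of the limit is $\fA$, so the span of the first $d$ eigensections converges smoothly to $\fA$.
  Hence there are invariant sections $g_T$ converging to the identity with $[|\delbar g_T|^2]_T\lesssim\nu(T)$.
  It follows that $\nu(T)>0$ for large $T$, since otherwise some $g_T$ would be a holomorphic isomorphism and \eqref{Eq_P} would hold.
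  It also follows from Proposition~\ref{Prop_Key}(2), as in the proof of \eqref{Eq_Recursion}, that
  \[
    \eta(T+1)\leq(1-c)\,\eta(T-1)+C\nu(T).
  \]

  By \eqref{Eq_Sup} and the min-max principle,
  \[
    |\log\nu(T+1)-\log\nu(T)|\lesssim\eta(T-1).
  \]
  In particular, $\nu(T+1)/\nu(T)\to1$.
  Dividing the preceding recursion by $\nu(T+1)$ then shows that $\eta/\nu$ is bounded.
  Consequently,
  \[
    \frac1{\nu(T+1)}\leq\frac{1+C\eta(T-1)}{\nu(T)}\leq\frac1{\nu(T)}+C',
  \]
  and so $\nu(T)\gtrsim1/T$.

  Suppose that $\sup|\nabla u_T|=o(T^{-1/2})$ along a sequence.
  Then $\bar u_T\fA$ is a $d$--dimensional space of invariant sections on which, by \eqref{Eq_UBar}, the quotient is $o(1/T)$.
  This contradicts $\nu(T)\gtrsim1/T$.
\end{proof}

It remains to show that the connections in the examples exist.
This follows from the regularisation method of \cite{BS}.

\begin{prop}
  \label{Prop_Existence}
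  For every holomorphic vector bundle $\sV$ on $\P^{n-1}$, the reflexive extension of $\sigma^*\sV$ to $(B,\omega_0)$ has an admissible HYM metric.
\end{prop}

\begin{proof}
  Fix a metric $h$ on $\sV$.
  On the blow-up of $\bar B$, set $\omega_\epsilon:=\omega_0+\epsilon\,\sigma^*\omega_{FS}$.
  On a compact K\"ahler manifold with non-empty boundary, the Dirichlet problem for HYM metrics is always solvable \cite{Donaldson}.
  Let $H_\epsilon$ be the solution for $\omega_\epsilon$ with boundary value $\sigma^*h$.
  We have
  \[
    |\Lambda_{\omega_\epsilon}\rF_{\sigma^*h}|\lesssim(|z|^2+\epsilon)^{-1}\lesssim\Delta_{\omega_\epsilon}\log(|z|^2+\epsilon).
  \]
  Proposition~\ref{Prop_Inequality}, whose proof works for any K\"ahler metric, and the maximum principle give $|\log((\sigma^*h)^{-1}H_\epsilon)|\lesssim1-\log|z|$.
  By Proposition~\ref{Prop_Interior}, a subsequence converges smoothly on $B\setminus\{0\}$ to a HYM metric.

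  The energy density of $H_\epsilon$ is a constant multiple of $\tr(\rF\wedge\rF)\wedge\omega_\epsilon^{n-2}$.
  By Stokes' theorem, its integral over $\{|z|\leq r\}$ equals the corresponding integral for $\sigma^*h$ plus a Chern--Simons term on $\{|z|=r\}$.
  For fixed $r<1$, both are bounded as $\epsilon\to0$.
  Hence the limit is admissible.
\end{proof}

\end{document}
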